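# The endpoint Hölder exponent for the density of states of quasi-periodic Jacobi operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider analytic one-frequency Jacobi operators whose off-diagonal coefficient may vanish. Let $L$ be the Lyapunov exponent, $\kappa\ge1$ the acceleration, and $\beta$ the exponential rate of rational approximation of the frequency. We prove that the integrated density of states is $1/(2\kappa)$-Hölder, with no loss in the exponent, near every energy at which $L>2\kappa\beta$. This proves a conjecture of You. We also show that the threshold $2\kappa\beta$ is optimal.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and let $\omega$ be irrational. Let $a:\mathbb T\to\mathbb R$ and $b:\mathbb T\to\mathbb C$ be analytic, with $b\not\equiv0$. Put $\tilde b(z)=\overline{b(\bar z)}$ and
$$(H(z)\phi)_n=-b(z+(n+1)\omega)\phi_{n+1}-\tilde b(z+n\omega)\phi_{n-1}+a(z+n\omega)\phi_n .$$
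Let $\mathcal N$ be the density of states measure of $H(x)$, $x\in\mathbb T$. Its distribution function is the integrated density of states (IDS). Set
$$B(z)=\begin{pmatrix}a(z)-E&-b(z)\tilde b(z)\\1&0\end{pmatrix},\qquad B_n(z)=B(z+(n-1)\omega)\cdots B(z),$$
$$L(E,y)=\lim_{n\to\infty}\frac1n\int_{\mathbb T}\log\|B_n(x+iy)\|\,dx-\int_{\mathbb T}\log|b(x)|\,dx .$$
Then $L(E)=L(E,0)$ is the usual Lyapunov exponent. Avila's acceleration [Av] and the approximation rate of $\omega$ are
$$\kappa(E)=\frac1{2\pi}\partial_y^+L(E,0),\qquad \beta=\beta(\omega)=\limsup_{k\to\infty}\frac{-\log\|k\omega\|}{k}.$$
Diophantine frequencies have $\beta=0$.

### Previous results

Tao and Voda [TV] extended a theorem of Goldstein and Schlag [GS] to Jacobi operators. They assumed $L>0$ and a strong Diophantine condition. For trigonometric polynomials $a,b$ of degree at most $d_0$, they obtained every Hölder exponent below $1/(n_b+2d_0)$, where $n_b$ is the number of zeros of $b$ on $\mathbb T$.

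You [Yo] conjectured the exponent $1/(2\kappa)$ for Schrödinger operators with $L>0$ and Diophantine frequency. The best results I know are the following.

- Han and Schlag [HS1, HS2] obtained every exponent **strictly below** $1/(2\kappa)$ for Diophantine frequencies. The paper [HS2] also treats block Jacobi matrices. Estimates at large coupling appear in [GYZ, CSZ, LWYZ].
- The endpoint $1/2$ is known at Diophantine frequencies for the noncritical almost Mathieu operator (Avila–Jitomirskaya [AJ]) and for noncritical type I operators (Ge–Jitomirskaya [GJ]). These results have $\kappa\le1$.
- For Schrödinger operators with Liouville frequencies, Han and Schlag [HS3] proved Hölder continuity when $L>4\kappa\beta$. Avila, Last, Shamis and Zhou [ALSZ] showed that it fails for sufficiently well approximated frequencies.
- Ye and You [YY] showed, for every $\kappa\ge1$, that no exponent above $1/(2\kappa)$ holds in general.

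### New results

When $L(E_0)>0$, the number $\kappa(E_0)$ is a nonnegative integer. If it is zero, then $\mathcal N$ vanishes near $E_0$ (see §2).

**Theorem 1.** *Let $E_0\in\mathbb R$ and $\kappa=\kappa(E_0)\ge1$. Suppose that $L(E_0)>2\kappa\beta(\omega)$. Then there are a neighborhood $J\subset\mathbb R$ of $E_0$ and a constant $C$ such that*
$$\mathcal N([E-r,E+r])\le Cr^{1/(2\kappa)}\qquad(E\in J,\ r>0).$$
*Both the IDS and $L$ are $1/(2\kappa)$-Hölder near $E_0$.*

This attains the optimal exponent for every $\kappa$, with no largeness assumption and no loss from the zeros of $b$. It also halves the arithmetic threshold of [HS3]. In particular, it improves both parts of the main theorem of [TV].

**Corollary 2.** *Let $a,b$ be trigonometric polynomials of degree at most $d_0$, with $d_0\ge1$. Suppose that $L>2d_0\beta$ on a compact interval $I$. Then for all $E\in I$, $r>0$ and $n\ge1$,*
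$$\mathcal N([E-r,E+r])\le Cr^{\frac1{2d_0}},\qquad \int_{\mathbb T}\#\big(\operatorname{spec}H_{[0,n-1]}(x)\cap[E-r,E+r]\big)\,dx\le Cnr^{\frac1{2d_0}}+4 .$$

The arithmetic threshold is sharp.

**Theorem 3.** *Consider the almost Mathieu operator, $a=2\lambda\cos2\pi x$ and $b\equiv-1$, with $\lambda>0$.*

1. *If $|\log\lambda|>2\beta$, the IDS is $\frac12$-Hölder.*
2. *If $|\log\lambda|<2\beta$, the IDS is not Hölder of any positive order.*

*Moreover, for each $\kappa\ge1$, the factor $2\kappa$ in the hypothesis of Theorem 1 cannot be lowered.*

The borderline case $L=2\kappa\beta$ is not treated.

### Method

We prove the resolvent bound $\|(H(x+iy)-E)^{-1}\|\le Cy^{-2\kappa}$ at suitable small heights $y$. Acting on functions holomorphic in a strip, $H-E$ has a cokernel of dimension at most $2\kappa$ (§2). A dimension count then approximates the Green function, at every scale, by a function with at most $2\kappa$ poles (§5). The error is controlled in §§3–4. Comparing the approximations on overlapping scales removes all losses (§6).

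The cokernel is a counterpart of the center bundle of the dual operator in [GJYZ, GJ]. The link between Riesz mass and acceleration in §3 follows [HS1, HS3], and the averaging over shifts follows [BJ, AJS]. The choice of boxes in §4 comes from [GS, TV]. Section 7 uses a harmonic approximation in the spirit of Helffer and Sjöstrand [HSj].

## 2. Preliminaries and an index formula

Multiplying $H$ by a constant, we assume $\int_{\mathbb T}\log|b|=0$. We use four known facts.

**(F1)** $L(E,y)$ is jointly continuous, and it is convex and piecewise affine in $y$ [AJS, Theorems 1.3–1.5]. For real $E$ it is even in $y$, since $B$ is real on $\mathbb T$.

**(F2)** Suppose that $B(\cdot+iy)$ has distinct Lyapunov exponents and that $L(E,\cdot)$ is affine near $y$. Then $B(\cdot+iy)$ has a dominated splitting [AJS, Theorem 1.2]. Domination is an open condition, and the invariant lines depend holomorphically on $z$ and $E$ [AJS, §§3, 6].

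**(F3)** Given $E_0$, $y_*$ and $\theta>0$, we have $\|B_n(z)\|\le Ce^{(L(E_0,y_*)+\theta)n}$ for all $n\ge0$, all $(E,\operatorname{Im}z)$ near $(E_0,y_*)$, and all frequencies near $\omega$. Likewise, near the real line, products of $n$ consecutive values of $b$ or of $\tilde b$ along an orbit have modulus at most $Ce^{\theta n}$. These bounds follow from unique ergodicity and submultiplicativity; see [AJS, §4].

**(F4)** The Thouless formula $L(E)=\int\log|E-t|\,d\mathcal N(t)$ holds on $\mathbb C$. Zeros of $b$ cause no difficulty. For nonreal $E$, the norm $\|B_n(x)\|$ is comparable to $|\det(H_{[0,n-1]}(x)-E)|$, which gives the formula off $\mathbb R$. Both sides are subharmonic, so it holds everywhere.

Fix a real $E_0$ with $L_0=L(E_0)>0$. Write
$$m=2\kappa(E_0),\qquad b_+=b(\cdot+\omega),\qquad D(y)=\int_{\mathbb T}\log|b(x+iy)|\,dx .$$
Choose $y_0>0$ so small that $a,b$ are holomorphic near $|\operatorname{Im}z|\le2y_0$ and $b\tilde b$ has no nonreal zeros there. We also require, for $|y|\le2y_0$,
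$$|D(y)|<L_0/4,\qquad L(E_0,y)=L_0+\pi m|y| .$$
We keep $E$ in a small complex neighborhood of $E_0$, so that $L(E,y)>L_0/2$ for these $y$.

Call a height $y$ **regular** (for $E$) if $0<|y|\le y_0$ and $L(E,\cdot)$ is affine near $y$. Off the real line, $B$ is conjugate by $\operatorname{diag}(1,b)$ to
$$A=\begin{pmatrix}a-E&-\tilde b\\ b_+&0\end{pmatrix}.$$
By (F2), near a line of regular height $y$ we have
$$A(z)=V(z+\omega)\operatorname{diag}(\lambda_+(z),\lambda_-(z))V(z)^{-1},\tag{2.1}$$
with $V,\lambda_\pm$ holomorphic, periodic and invertible. The means over this line satisfy
$$\int\log|\lambda_-|=D(y)+D(-y)-L(E,y)<D(y)<L(E,y)=\int\log|\lambda_+| .\tag{2.2}$$
Hence $L(\cdot,y)$ is harmonic wherever domination holds. By the Cauchy–Riemann equations,
$$\partial_yL(E,y)=-2\pi\operatorname{wind}\lambda_+ .\tag{2.3}$$

It follows that $\kappa(E_0)$ is an integer. Also, for $E$ near $E_0$, the slopes of $L(E,\cdot)$ at $\pm y_0$ are $\pm\pi m$. So $L(E,\cdot)$ has at most $m$ corners in $[-y_0,y_0]$, and
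$$|L(E,y)-L(E)|\le\pi m|y|\qquad(|y|\le y_0).\tag{2.4}$$
If $m=0$, then $L=L(\cdot,y_0)$ is harmonic near $E_0$, and $\mathcal N$ vanishes there by (F4). From now on, $m\ge2$ and $L_0>m\beta$, and $E$ is real and close to $E_0$.

Let $Uf=f(\cdot+\omega)$ and
$$\mathcal H=a-E-b_+U-\tilde bU^{-1}.$$
Let $X_\rho$ be the Hardy space of $1$-periodic holomorphic functions on $|\operatorname{Im}z|<\rho$, with $\|u\|^2=\sum_k|\hat u_k|^2e^{4\pi\rho|k|}$.

**Lemma 4.** (a) *On each line of regular height, $\mathcal H$ has an inverse $\sum_{l\in\mathbb Z}g_l(z)U^l$. The $g_l$ are holomorphic near these lines and decay exponentially in $l$, locally uniformly in $z$. The matrix $G(s,t)=g_{t-s}(z+s\omega)$ is the inverse of $H(z)-E$ on $\ell^\infty(\mathbb Z)$.*

(b) *If $\rho>0$ is regular, then $\mathcal HX_\rho$ has codimension at most $m$ in $X_\rho$.*

*Proof.* (a) Let $\mathcal W_y$ be the Banach algebra of series $\sum f_lU^l$, with $f_l$ continuous on $\mathbb T+iy$ and $\sum\|f_l\|_\infty<\infty$. It acts on $L^2(\mathbb T+iy)$. It also acts on $\ell^\infty(\mathbb Z)$, by restriction to an orbit. By (2.1),
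$$A-b_+U=V(\cdot+\omega)\operatorname{diag}(\lambda_+-b_+U,\ \lambda_--b_+U)\,V^{-1}.\tag{2.5}$$
By (2.2) and unique ergodicity, $\lambda_+^{-1}b_+U$ and $(b_+U)^{-1}\lambda_-$ have spectral radius less than one. So both diagonal entries are inverted by exponentially convergent Neumann series with holomorphic coefficients.

The lower right entry of $A-b_+U$ is $-b_+U$, and its Schur complement is $\mathcal H$. Thus $\mathcal H^{-1}$ is the upper left entry of $(A-b_+U)^{-1}$.

(b) Let $\Pi_+$ and $\Pi_-$ project $L^2(\mathbb T+iy)$ onto the Fourier modes $k\ge0$ and $k<0$. They commute with $\mathcal W_y$ modulo compact operators. For an invertible matrix $T$ over $\mathcal W_y$ we may therefore define
$$w_y(T)=-\operatorname{ind}\Pi_+T\Pi_+=\operatorname{ind}\Pi_-T\Pi_- .$$
This integer is homotopy invariant and is additive under products and direct sums. It vanishes on $U$. On a nonvanishing function it equals the winding number, by the Toeplitz index theorem.

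The diagonal entries in (2.5) are homotopic through invertible elements to $\lambda_+$ and $-b_+U$. The factor $V(\cdot+\omega)$ is homotopic to $V$. On the other hand, the Schur factorization makes $A-b_+U$ homotopic to $\mathcal H\oplus(-b_+U)$. With (2.3), this gives
$$w_y(\mathcal H)=\operatorname{wind}\lambda_+=-\partial_yL(E,y)/2\pi .$$

Now identify $X_\rho$ with $\Pi_+L^2(\mathbb T-i\rho)\oplus\Pi_-L^2(\mathbb T+i\rho)$. Modulo compact operators, $\mathcal H$ is the direct sum of its two compressions. Indeed, the difference has finite rank for trigonometric polynomial coefficients, and the general case is a norm limit. Therefore
$$\operatorname{ind}(\mathcal H|_{X_\rho})=w_\rho(\mathcal H)-w_{-\rho}(\mathcal H)\ge-m .$$
By (a), $\mathcal H$ is injective on $X_\rho$, and (b) follows. ∎

## 3. Transfer matrices on most horizontal lines

Write $v_n=\log\|B_n\|$.

**Lemma 5.** *Given $K\ge1$ and $\eta>0$, there is $C_1$ with the following property. Let $E$ be close enough to $E_0$, let $q$ be a large enough continued fraction denominator of $\omega$, and let $e^{-L_0q}\le d\le1$. There is a set $Y\subset\mathbb R$ of measure at most $C_1q^2d$ such that, whenever $|\operatorname{Im}z|\le2/q$, $\operatorname{Im}z\notin Y$ and $0\le n\le Kq$,*
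$$v_n(z)\ge L_0n-\eta q-m\,\frac{n+q}{q}\log\frac1d,\tag{3.1}$$
$$|v_n(z+t)-v_n(z)|\le\eta q+C_1q\,\frac{\log(1+r/d)}{\log(1/r)}\qquad(t\in\mathbb R,\ |t|\le r\le1/q).\tag{3.2}$$

*Proof.* Take $\theta>0$ small. By (F3), choose $h<\min(\theta,y_0/2)$ so that $v_n\le(L_0+\theta)n+C$ on the closure of $S=\{|\operatorname{Im}z|<h\}/\mathbb Z$. On $\partial S$, domination and unique ergodicity give $v_n\ge(L_0-\theta)n-C$. Both bounds are uniform for $E$ near $E_0$.

Let $\mu_n$ be the Riesz measure of $v_n$ on $S$. The function $\ell_n(y)=\int v_n(x+iy)\,dx$ is even and convex, and $\ell_n(h)\ge nL(E,h)$. Jensen's formula, (F1), and (F3) at height $2h$ give
$$\mu_n(S)\le\frac{\ell_n(2h)-\ell_n(h)}{\pi h}\le(m+\theta)n+C\tag{3.3}$$
for $E$ close enough to $E_0$. The Riesz representation is
$$v_n=w_n-\int\mathcal G(\cdot,\zeta)\,d\mu_n(\zeta),\qquad |w_n-L_0n|\le\theta n+C,\tag{3.4}$$
with $w_n$ harmonic. Here $\mathcal G$ is the periodization of the Green function of the strip,
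$$\mathcal G_0(z,\zeta)=\log\left|\frac{\cosh(\pi(z-\bar\zeta)/4h)}{\sinh(\pi(z-\zeta)/4h)}\right|\le\log\coth\frac{\pi|\operatorname{Re}(z-\zeta)|}{4h}.$$

The points $k-j\omega$, with $k\in\mathbb Z$ and $0\le j<q$, are $1/(2q)$-separated. Treating the nearest point separately and comparing the other terms with an integral, we get
$$\sum_{j=0}^{q-1}\mathcal G(z-j\omega,\zeta)\le4\pi hq+C+\log^+\frac1{|\operatorname{Im}(z-\zeta)|}.\tag{3.5}$$

Let $Y$ be the set of $y$ such that
$$\int\log^+\frac d{|y-\operatorname{Im}\zeta|}\,d\mu_n(\zeta)>1\quad\text{for some }n\le(K+1)q .$$
The integral of the left side over $y$ is $2d\mu_n(S)$. Hence $|Y|\le Cq^2d$.

For $\operatorname{Im}z\notin Y$, (3.4) and (3.5) give
$$\frac1q\sum_{j=0}^{q-1}v_{n+q}(z-j\omega)\ge(L_0-\theta)(n+q)-\frac{\mu_{n+q}(S)}q\Big(4\pi hq+C+\log\frac1d\Big)-C .$$
By submultiplicativity, each $v_{n+q}(z-j\omega)$ is at most $v_n(z)+(L_0+\theta)q+C$. Now use (3.3) and $\log(1/d)\le L_0q$. We obtain (3.1) with $\eta q$ replaced by $C'\theta q+C$, where $C'$ depends only on $K,m,L_0$. This proves (3.1) for small $\theta$ and large $q$.

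For (3.2), note that by (3.4) the function
$$v_n-\int_{|\zeta-z|<h/2}\log|\cdot-\zeta|\,d\mu_n(\zeta)$$
is harmonic and $O(q)$ on the disc of radius $h/4$ about $z$. It therefore changes by $O(qr)$ between $z$ and $z+t$. Since $v_n(z)\ge-Cq$ by (3.1), we also get
$$\mu_n\{|\zeta-z|<\sqrt r\}\le Cq/\log(1/r).$$

At each of $z$ and $z+t$, replacing $|\cdot-\zeta|$ by $\max(d,|\cdot-\zeta|)$ changes the logarithmic potential by at most $1$, because $\operatorname{Im}z\notin Y$. The modified integrands at these two points differ by at most $\log(1+r/d)$ for all $\zeta$. They differ by at most $2\sqrt r$ when $|\zeta-z|\ge\sqrt r$. Since $2+Cq\sqrt r\le\eta q$ for large $q$, (3.2) follows. ∎

## 4. The Green function beyond the first return time

Call $y>0$ **admissible** if all heights in $[y/2,2y]$ are regular. By evenness, their negatives are regular too.

**Proposition 6.** *There are $\sigma,\varepsilon\in(0,1/4]$ and a real neighborhood $J$ of $E_0$ such that the following holds for all small $\rho>0$, uniformly in $E\in J$. Let $q$ be the least positive integer with $\|q\omega\|<\rho^{1-\varepsilon}$. If $|\operatorname{Im}z|\in[\rho^{1+\varepsilon},\rho]$ is admissible, then*
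$$\sum_l|g_l(z)|\le2e^{L_0q},\qquad\sum_{|l|\ge q/2}|g_l(z)|\le\rho^{\sigma-m}.\tag{4.1}$$

*Proof.* Put $\gamma=(L_0-m\beta)/4$ and $\sigma=\gamma/L_0$. Fix
$$k_0=\lceil L_0/\gamma\rceil,\quad k_1=k_0+k_0^2,\quad k_2=60k_0k_1,\quad K=2k_1+k_2,\quad\eta=\frac{\gamma}{80k_2}.$$
We choose $\varepsilon$ small in terms of these constants, and then take $\rho$ small.

The integer $q$ is a continued fraction denominator, and $q\to\infty$ as $\rho\to0$. The points $0,\omega,\dots,(q-1)\omega$ are $\rho^{1-\varepsilon}$-separated on $\mathbb T$, so $q\rho^{1-\varepsilon}\le1$. Write $\rho=e^{-\tau q}$. By the definition of $\beta$, we have $(1-\varepsilon)\tau\le\beta+o(1)$. Hence
$$\Lambda:=L_0-m\tau\ge3\gamma .$$

Apply Lemma 5 with $K$, $\eta/2$ and $d=\rho^{1+\varepsilon}q^{-3}$. Then $|Y|=o(\rho^{1+\varepsilon})$. So for each admissible $y\in[\rho^{1+\varepsilon},\rho]$ there are heights outside $Y$ in both $(y/2,y)$ and $(y,2y)$, and similarly for $-y$. The sums in (4.1) are subharmonic between these heights. By the maximum principle, it suffices to prove (4.1) on a line of regular height $y\notin Y$ with $|y|\le2\rho$.

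For $z$ on such a line, put $N_{ij}=\|B_{j-i}(z+i\omega)\|$. By (F3) and (3.1), for $0\le j-i\le Kq$,
$$e^{\Lambda(j-i)-m\tau q-\eta q}\le N_{ij}\le e^{L_0(j-i)+\eta q}.\tag{4.2}$$
Also, products of at most $Kq$ consecutive values of $b$ or of $\tilde b$ have modulus at most $e^{\eta q}$.

**Finite boxes.** Let $f_I=\det(H_I(z)-E)$ and $c_i=(b\tilde b)(z+i\omega)$. Then
$$B_{j-i}(z+i\omega)=\begin{pmatrix}f_{[i,j-1]}&-c_if_{[i+1,j-1]}\\ f_{[i,j-2]}&-c_if_{[i+1,j-2]}\end{pmatrix}.$$
Take $(i,j)=(-n,n)$, with $n\le k_1q$ chosen below. Let $I$ be the interval appearing in the largest entry, which has modulus at least $N_{-n,n}/2$. Let $G_I=(H_I(z)-E)^{-1}$, extended by zero.

For $s\le t$ in $I$, Cramer's rule expresses $G_I(s,t)$ and $G_I(t,s)$ as $f_{I\cap(-\infty,s)}f_{I\cap(t,\infty)}/f_I$ times a product of values of $b$ or $\tilde b$. If $I$ starts at $-n+1$, multiply the numerator and the denominator by $c_{-n}$. In either case,
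$$|G_I(s,t)|,\ |G_I(t,s)|\le2e^{\eta q}\,\Gamma(s,t+1),\qquad\Gamma(s,t):=\frac{N_{-n,s}N_{t,n}}{N_{-n,n}}.\tag{4.3}$$

Suppose that, on the whole line, $S_0$ bounds $\sum_l|G_I(0,l)|$ and $S_1$ bounds $|G_I(0,l)|$ at the two endpoints $l$ of $I$. The resolvent identity gives
$$\sum_l|g_l(z)-G_I(0,l)|\le CS_1\sup_{\operatorname{Im}z'=y}\sum_l|g_l(z')| .$$
The supremum is finite by Lemma 4. So if $CS_1\le1/2$, then
$$\sum_l|g_l|\le2S_0,\qquad\sum_{|l|\ge q/2}|g_l|\le\sum_{|l|\ge q/2}|G_I(0,l)|+2CS_0S_1.\tag{4.4}$$

**Case 1: $m\tau\le L_0/40$.** This is the only case when $\beta=0$. Take $n=\lfloor q/4\rfloor$. By (4.2) and (4.3),
$$|G_I(0,l)|\le2e^{-L_0|l|+\frac32m\tau q+4\eta q}\le e^{-L_0|l|+L_0q/20}.$$
We may take $S_0=Ce^{L_0q/20}$ and $S_1=Ce^{-L_0q/5}$. Since $G_I(0,l)=0$ for $|l|\ge q/2$, (4.4) gives (4.1).

**Case 2: $m\tau>L_0/40$.** Apply (3.2) with $r=\rho^{1-\varepsilon}$. The quotient of logarithms there is at most $3\varepsilon+o(1)$. So for small $\varepsilon$ the norms are almost $q$-periodic:
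$$|\log N_{i+q,j+q}-\log N_{ij}|\le\eta q\qquad(0\le j-i\le Kq).\tag{4.5}$$

We also need a four-point inequality. Let $T_1,T_2,T_3$ be $2\times2$ matrices, let $p,p'$ be unit rows and let $v,v'$ be unit columns. Then
$$(pT_3T_2T_1v)(p'T_2v')-(pT_3T_2v')(p'T_2T_1v)=\det\begin{pmatrix}pT_3\\p'\end{pmatrix}\det T_2\,\det(T_1v,v').$$
Take suprema over the unit vectors. For $i\le s\le t\le j\le i+Kq$, this gives
$$|N_{ij}N_{st}-N_{it}N_{sj}|\le e^{2\eta q}N_{is}N_{tj}.\tag{4.6}$$

*Growth over one period.* We claim that
$$N_{i,j+q},\ N_{i-q,j}\ \ge\ e^{(\Lambda-\gamma/10)q}N_{ij}\qquad(k_0q\le j-i\le2k_1q).\tag{4.7}$$
Put $\alpha_k=\log N_{i,j+kq}$. For $1\le k<k_2$, apply (4.6) to the points $i,\ i+q,\ j+kq,\ j+(k+1)q$. The right side is at most $e^{2L_0q+4\eta q}$. By (4.2), the norm for an interval of length between $k_0q$ and $Kq$ is at least $e^{2L_0q}$. So the second product on the left is at least $e^{4L_0q}$, and the two products agree within a factor $2$. With (4.5), this gives
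$$|\alpha_{k+1}-2\alpha_k+\alpha_{k-1}|\le3\eta q .$$
By (4.2), $\alpha_{k_2}\ge\Lambda k_2q$ and $\alpha_0\le3k_1L_0q$. Therefore
$$\alpha_1-\alpha_0\ge\frac{\alpha_{k_2}-\alpha_0}{k_2}-3k_2\eta q\ge\Big(\Lambda-\frac\gamma{20}-3k_2\eta\Big)q .$$
Since $(3k_2+1)\eta\le\gamma/20$, this and (4.5) prove (4.7).

*The bound on $\Gamma$.* Take $n=k_1q$ and put $\vartheta=e^{-(\Lambda-\gamma/5)q}\le e^{-2\gamma q}$. Let $s,t\in[-q,q]$ with $0\le l=t-s\le q$. By (4.5) and (4.6),
$$N_{-n,s}N_{t,n}\le e^{\eta q}N_{-n,s}N_{t-q,n-q}\le e^{\eta q}N_{-n,n-q}N_{t-q,s}+e^{3\eta q}N_{-n,t-q}N_{s,n-q}.$$
Use (4.7) to replace the endpoint $n-q$ by $n$. This yields
$$\Gamma(s,t)\le\vartheta\big(e^{L_0(q-l)}+\Gamma(t-q,s)\big).$$
Similarly,
$$N_{-n,t-q}N_{s,n}\le e^{\eta q}N_{q-n,t}N_{s,n}\le e^{\eta q}N_{q-n,n}N_{s,t}+e^{3\eta q}N_{q-n,s}N_{t,n},$$
which yields
$$\Gamma(t-q,s)\le\vartheta\big(e^{L_0l}+\Gamma(s,t)\big).$$
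Together these give $\Gamma(s,t)\le2\vartheta e^{L_0q}(e^{-L_0l}+\vartheta)$. Since $\vartheta e^{L_0q}=\rho^{-m}e^{\gamma q/5}$, we conclude that
$$\Gamma(s,t)\le4\rho^{-m}e^{\gamma q/5-2\gamma(t-s)}.\tag{4.8}$$

By (4.7), moving $t$ right or $s$ left by $q$ multiplies $\Gamma$ by at most $e^{-2\gamma q}$, as long as the point stays at distance at least $k_0q$ from $\pm n$. Hence (4.8) holds for $\Gamma(0,t)$ with $0\le t\le n-k_0q$, and for $\Gamma(s,1)$ with $-n+k_0q\le s\le1$.

For $t>n-k_0q$, (4.2) gives $\Gamma(0,t)\le e^{(L_0k_0+\eta)q}\,\Gamma(0,n-k_0q)$. Our constants satisfy $2\gamma(k_1-k_0)\ge L_0(k_0+4)$ and $\rho^{-m}\le e^{(L_0-3\gamma)q}$. So $2e^{\eta q}\Gamma(0,t)\le e^{-3L_0q}$ for these $t$. The same argument applies at the left end.

By (4.3),
$$|G_I(0,l)|\le\rho^{-m}e^{\gamma q/4-2\gamma|l|}+e^{-3L_0q},$$
and we may take $S_0=e^{L_0q}$ and $S_1=e^{-3L_0q}$. The tail in (4.4) is then at most $C\rho^{-m}e^{-3\gamma q/4}+1$. Finally, $\tau\le L_0/2$ implies $e^{-\gamma q/2}\le\rho^\sigma$. This proves (4.1). ∎

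## 5. Approximation with at most $m$ poles

For regular $y>0$, put
$$M(y)=y^m\sup_{|\operatorname{Im}z|=y}\sum_l|g_l(z)| .$$
Fix $E\in J$, $x\in\mathbb R$ and a sequence $\xi$ with $|\xi_l|\le1$. Let $g=\sum_l\xi_lg_l$. In §§5–6, all constants and smallness thresholds are independent of $E$, $x$ and $\xi$.

**Lemma 7.** *Let $\rho$ be small and admissible. There are a polynomial $P(w)=\sum_{j=0}^mp_jw^j$ with $\max_j|p_j|=1$ and a holomorphic function $\varphi$ on $|w|<1$ with $|\varphi|\le C(M(\rho)+1)$, such that*
$$|\rho^mP(w)g(x+\rho w)-\varphi(w)|\le C\rho^\sigma\tag{5.1}$$
*whenever $|w|<1$ and $\rho|\operatorname{Im}w|$ is admissible and at least $\rho^{1+\varepsilon}$.*

*Proof.* Let $\chi(w)=\exp(1-\cosh w)$. For $|\operatorname{Im}w|\le1$ we have $|\chi(w)|\le\exp(1-\frac14e^{|\operatorname{Re}w|})$. Let $q$ be as in Proposition 6. For a polynomial $P$ of degree at most $m$, define
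$$F_P(z)=\sum_{|l|<q/2}\xi_l\sum_{k\in\mathbb Z}(P\chi)\Big(\frac{z-x-l\omega-k}{\rho}\Big).$$
This function is periodic and holomorphic near $|\operatorname{Im}z|\le\rho$. It depends linearly on $P$, which ranges over a space of dimension $m+1$. By Lemma 4(b), there is a nonzero $P$ such that
$$F_P=\mathcal Hu\quad\text{for some }u\in X_\rho .$$
Normalize $P$ so that $\max|p_j|=1$.

The centers $x+l\omega+k$ are $\rho^{1-\varepsilon}$-separated, so $|F_P|\le C$ on the strip. At regular heights,
$$u(z)=\sum_{l'}g_{l'}(z)F_P(z+l'\omega).\tag{5.2}$$
In particular, $u$ extends holomorphically across the boundary of the strip. By (4.1), the maximum principle and $q\le1/\rho$, we have $|u|\le Ce^{L_0/\rho}$ throughout the strip.

Put $R=\rho^{-\varepsilon}/2$. Let $z=x+\rho w$, with $|\operatorname{Re}w|\le R$ and $|\operatorname{Im}z|\in[\rho^{1+\varepsilon},\rho]$ admissible. Insert the definition of $F_P$ into (5.2) and split the terms into three groups.

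- The terms with $|l'|\ge q/2$ contribute $O(\rho^{\sigma-m})$, by (4.1).
- The terms with $l'=l$ and $k=0$ contribute $(P\chi)(w)g(z)+O(\rho^{\sigma-m})$, again by (4.1).
- In every other term, $|(l'-l)\omega-k|\ge\rho^{1-\varepsilon}$, because $|l'-l|<q$. So $P\chi$ is evaluated at a point whose real part has modulus at least $R$. These terms contribute at most $Ce^{L_0/\rho}\exp(-e^R/5)\le1$.

Hence
$$\rho^mu(x+\rho w)=\rho^m(P\chi)(w)g(x+\rho w)+O(\rho^\sigma).\tag{5.3}$$

Consider $\rho^m\chi(w)u(x+\rho w)$ on the rectangle $|\operatorname{Re}w|\le R$, $|\operatorname{Im}w|\le1$. On the horizontal sides it is bounded by $C(M(\rho)+1)$, by (5.3). On the vertical sides it is bounded by $1$, by the decay of $\chi$. The maximum principle bounds it inside the rectangle. Since $\chi$ and $1/\chi$ are bounded on the unit disc, the function $\varphi(w)=\rho^mu(x+\rho w)/\chi(w)$ has the required properties. ∎

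## 6. The sharp resolvent bound

Call $y>0$ **good** if all heights in $[y/4,4y]$ are regular. Then all heights in $[y/2,2y]$ are admissible. Since $L(E,\cdot)$ has at most $m$ corners, every interval $[s,17^ms]$ with $s$ small contains a good height.

**Proposition 8.** *There is $C_*$ such that, for all $E\in J$ and all sufficiently small good $y$,*
$$\sup_x\|(H(x+iy)-E)^{-1}\|_{\ell^\infty\to\ell^\infty}\le C_*y^{-m}.$$

*Proof.* It suffices to bound $\Phi(y)=y^m|g(x+iy)|$ uniformly in $x$ and $\xi$.

Put $\delta=\min(\sigma,\varepsilon/10)$ and $s_n=\exp(-(1+\delta)^n)$. For large $n$, choose a good height $\rho_n\in[s_n,17^ms_n]$. Then
$$\rho_{n+1}\le C\rho_n^{1+\delta},\qquad\rho_{n+4}\ge2\rho_n^{1+\varepsilon}.$$

**Step 1: a bound with a small loss.** Apply Lemma 7 with $\rho=\rho_n$. Let $y\in[\rho_{n+4},\rho_{n+1}]$ be good. Put $t=y/\rho$ and $\|P\|_t=\max_j|p_j|t^j$, so that $\|P\|_t\ge t^m$.

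By scaling and compactness, there is a circle centered at $it$, of radius at most $t/2$, on which $|P|\ge c\|P\|_t$, where $c>0$ depends only on $m$. Estimate (5.1) holds on this circle, and $g(x+\rho w)$ is holomorphic inside it. The maximum principle gives
$$\Phi(y)\le C\frac{t^m}{\|P\|_t}\Big(\sup_{|w|\le2t}|\varphi(w)|+\rho^\sigma\Big).\tag{6.1}$$
The same argument applies at $x-iy$. Taking suprema over $x$ and $\xi$, we get
$$M(\rho_{n+1})\le C(M(\rho_n)+1).$$
Proposition 6 bounds the first term of this sequence uniformly in $E$. So $M(\rho_n)$ grows at most exponentially in $n$, while $\rho_n$ decays doubly exponentially. For large $n$ and $\rho=\rho_n$ it follows that
$$|\varphi|\le\rho^{-\delta/10},\qquad|\varphi(w)-\varphi(0)|\le2\rho^{-\delta/10}|w| .\tag{6.2}$$

**Step 2: comparison of scales.** We claim the following for large $n$. If $y\in[\rho_{n+4},\rho_{n+3}]$ is good and $\Phi(y)\ge1$, then
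$$\Phi(y)\le C(\Phi(\rho_{n+2})+1),\qquad|\Phi(\rho_{n+2})-\Phi(\rho_{n+1})|\le\rho_n^{\delta/2}.\tag{6.3}$$

Indeed, (6.1), (6.2) and $\Phi(y)\ge1$ force
$$|p_j|\le C\rho^{-\delta/10}t^{m-j}.$$
The right side is less than $1$ for $j<m$, so $|p_m|=1$. Let $t'$ be either $\rho_{n+1}/\rho$ or $\rho_{n+2}/\rho$. Both $t'$ and $t/t'$ are $O(\rho^\delta)$. Hence
$$|P(it')|=(t')^m\big(1+O(\rho^{9\delta/10})\big).$$
Evaluating (5.1) at $w=it'$ and using (6.2), we find
$$\Phi(\rho t')=|\varphi(0)|+O(\rho^{4\delta/5}).$$
This gives the second inequality in (6.3). It also gives the first, because $\Phi(y)\le C(|\varphi(0)|+1)$ by (6.1) and (6.2).

**Step 3: summation.** Fix $n_0$ so that the claim holds for $n\ge n_0$ and $\sum_{n\ge n_0}\rho_n^{\delta/2}\le1$. Let $y\in[\rho_{n+4},\rho_{n+3}]$ be good, with $n\ge n_0$. We may assume $\Phi(y)\ge1$. By (6.3), it suffices to bound $\Phi(\rho_{n+2})$, so we may also assume $\Phi(\rho_{n+2})\ge2$.

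Apply the claim successively to the pairs $(n,y)$, $(n-1,\rho_{n+2})$, $(n-2,\rho_{n+1})$, and so on down to the index $n_0$. Its hypothesis persists, because each value $\Phi(\rho_k)$ reached differs from $\Phi(\rho_{n+2})$ by at most $1$. We conclude that
$$\Phi(\rho_{n+2})\le\Phi(\rho_{n_0+1})+1\le M(\rho_{n_0+1})+1\le C .\qquad∎$$

### Proof of Theorem 1

Shrink $J$ if necessary. Let $E\in J$ and let $r$ be small; for other $r$ the estimate is trivial. Choose a good $y\in[s,17^ms]$, where $s=(4C_*r)^{1/m}$. By Proposition 8, $H(x+iy)-E'$ is invertible on $\ell^\infty$ for all real $x$ and all complex $E'$ with $|E'-E|<3r$.

So for these $E'$, the transfer cocycle $A/b_+$ on the line of height $y$ has no nonzero bounded two-sided orbit. By the Sacker–Sell theorem [SS], a continuous invertible linear cocycle with this property over a compact minimal base has an exponential dichotomy. The exponents here are
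$$L(E',y)-D(y)>0>D(-y)-L(E',y).$$
Both bundles are therefore lines, and the cocycle is dominated. Thus $L(\cdot,y)$ is harmonic on $|E'-E|<3r$.

By (F4), the mean value property of $L(\cdot,y)$, and (2.4),
$$\log2\cdot\mathcal N([E-r,E+r])\le\int\log^+\frac{2r}{|E-t|}\,d\mathcal N(t)=\int_0^1L(E+2re^{2\pi i\theta})\,d\theta-L(E)\le2\pi my .$$
Since $y\le Cr^{1/m}$, this is the required bound.

The statement for $L$ follows from (F4) and Privalov's theorem: the Hilbert transform locally preserves Hölder classes of order in $(0,1)$. ∎

### Proof of Corollary 2

The entries of $B_n$ are trigonometric polynomials of degree at most $d_0(n+1)$. By convexity, $\kappa\le d_0$. The first bound follows from Theorem 1 and compactness.

The matrix $H_{[0,kn-1]}$ differs from a direct sum of $k$ blocks of length $n$ by a matrix of rank at most $2k$. So their eigenvalue counts in an interval differ by at most $4k$. Integrate in $x$, divide by $k$, and let $k\to\infty$ to get the second bound. ∎

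## 7. Sharpness: proof of Theorem 3

Aubry duality gives $\mathcal N_\lambda(I)=\mathcal N_{1/\lambda}(I/\lambda)$, so we may assume $\lambda\ge1$. Then $L=\log\lambda$ on the spectrum $\Sigma$ [BJ], and $\kappa\le1$. Part 1 follows from Theorem 1 and compactness.

For part 2, fix $\beta'$ with $\frac12\log\lambda<\beta'<\beta$. We work along convergents $p/q$ for which $\hbar=q\omega-p$ satisfies $|\hbar|\le e^{-\beta'q}$. We will find intervals of $\mathcal N$-measure at least $|\hbar|^3/3$ that are shorter than any prescribed power of $|\hbar|$.

The notation below is local to this section. We write $X=O^*(Y)$ if $|X|\le e^{o(q)}|Y|$. A superscript $\circ$ marks a quantity computed with the frequency $p/q$.

**Step 1: reduction to $q\mathbb Z$.** Let $f_I=\det(E-H_I(x))$, and put
$$W(x,E)=f_{[1,q-1]},\qquad t=\frac1W,\qquad d=E-a(x)-\frac{f_{[2,q-1]}}{f_{[1,q-1]}}-\frac{f_{[1-q,-2]}}{f_{[1-q,-1]}}.$$
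Given a function $\psi$ on $\mathbb R$, set $\phi_{jq}=\psi(x+j\hbar)$ and solve $(E-H(x))\phi=0$ at the intermediate sites. This is possible in each block where $W\ne0$. By Cramer's rule, the residual at the site $jq$ is $(S\psi)(x+j\hbar)$, where
$$(S\psi)(x)=d(x,E)\psi(x)-t(x,E)\psi(x+\hbar)-t(x-\hbar,E)\psi(x-\hbar).$$
Put $V(x,E)=d(x,E)-t(x,E)-t(x-\hbar,E)$.

**Step 2: a nondegenerate well.** For the frequency $p/q$, the trace of the transfer matrix over one period is $d^\circ W^\circ$. Chambers' formula (see [AMS]) states that this trace equals $\Delta(E)-2\lambda^q\cos2\pi qx$. Here $\Delta$ is monic of degree $q$, with all its zeros in $[-2-2\lambda,2+2\lambda]$. Thus
$$V^\circ=\frac{\Delta(E)-2-2\lambda^q\cos2\pi qx}{W^\circ}.\tag{7.1}$$

Let $E_*$ be the largest solution of $\Delta(E)=2\lambda^q+2$. It lies in the spectrum of $H^\circ(0)$, to the right of all zeros of $\Delta$. Taking the logarithmic derivative of $\Delta$ gives $\Delta'(E_*)\ge cq\lambda^q$. Differentiating the trace gives $\Delta'(E)=\sum_{j=0}^{q-1}W^\circ(j/q,E)$. So there is $x_*\in q^{-1}\mathbb Z$ with
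$$W^\circ(x_*,E_*)\ge c\lambda^q .$$

By continuity of the spectrum in the frequency [AMS], $\operatorname{dist}(E_*,\Sigma)\to0$. Consider the complex polydisc of radius $1/q$ about $(x_*,E_*)$. For $I\subset[-q,q]$, (F3) and telescoping of the transfer matrices give, on this polydisc,
$$f_I,\ f_I^\circ=O^*(\lambda^{|I|}),\qquad f_I-f_I^\circ=O^*(\hbar\lambda^{|I|}).$$
By Cauchy's estimates, on a smaller polydisc of radius $e^{-o(q)}$ we have $|W|,|W^\circ|\ge c\lambda^q/2$ and
$$\lambda^qt=O^*(1),\qquad V=O^*(1),\qquad V-V^\circ=O^*(\hbar).$$
After halving the radius, the same three bounds hold for derivatives of any fixed order.

By (7.1), $V^\circ=\partial_xV^\circ=0$ at $(x_*,E_*)$. The derivatives $\partial_x^2V^\circ$ and $\partial_EV^\circ$ are positive there, with logarithms $o(q)$. So the Jacobian of $(V^\circ,\partial_xV^\circ)$ at this point has an inverse of norm $O^*(1)$. Since $\hbar$ is exponentially small, the inverse function theorem gives a real point
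$$(x_c,E_c)=(x_*,E_*)+O^*(\hbar)$$
at which $V=\partial_xV=0$. At this point put $\alpha=\frac12\partial_x^2V$, $\alpha'=\partial_EV$ and $t_c=t$. The numbers $\alpha$, $\alpha'$ and $\lambda^qt_c$ are positive, with logarithms $o(q)$.

**Step 3: quasimodes.** Set
$$\ell=(t_c\hbar^2/\alpha)^{1/4},\qquad\delta=\hbar/\ell,\qquad x=x_c+\ell s,\qquad E=E_c-\alpha\ell^2\mu/\alpha' .$$
Then $|\delta|=|\hbar|^{1/2}\lambda^{q/4}e^{o(q)}$. Because $\log\lambda<2\beta'$, there is a fixed $c_0>0$ such that $\zeta=|\hbar|^{c_0}$ satisfies $\ell,|\delta|\le\zeta^2$ for large $q$. In particular, $\ell\ge|\hbar|$.

Let $\nabla^\pm$ be the forward and backward difference quotients in $s$ with step $\delta$. Then
$$\frac S{\alpha\ell^2}=-\nabla^-\frac t{t_c}\nabla^++\frac V{\alpha\ell^2}.$$
Expand this by Taylor's formula. A term of total order $k\ge1$ in $(\ell,\delta)$ has coefficient $O^*(\zeta^{2k})$, which is $O(\zeta^k)$. So for each fixed $K$,
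$$\frac S{\alpha\ell^2}=-\partial_s^2+s^2-\mu+\sum_{k=1}^K\zeta^kQ_k(s,\partial_s,\mu)+O(\zeta^{K+1}).$$
The $Q_k$ are real polynomials whose degrees and coefficients are bounded independently of $q$. The remainder bound holds pointwise for $|s|\le2\log(1/|\hbar|)$ and bounded $\mu$, when the operator acts on $e^{-s^2/2}$ times a polynomial of bounded degree and coefficients.

We solve order by order, with
$$\mu=1+\sum_{k=1}^K\zeta^k\mu_k,\qquad\psi=\Big(1+\sum_{k=1}^K\zeta^kP_k(s)\Big)e^{-s^2/2}.$$
The equation at order $k$ is
$$(-\partial_s^2+s^2-1)(P_ke^{-s^2/2})=(\mu_k+R_k(s))e^{-s^2/2},$$
where $R_k$ is a real polynomial determined by the earlier steps. Choose $\mu_k$ to cancel the zeroth Hermite coefficient of $R_k$, and solve for $P_k$ in Hermite polynomials. All degrees and coefficients stay bounded independently of $q$.

Finally, set $\psi=0$ for $|s|>\log(1/|\hbar|)$. The resulting error is smaller than every power of $|\hbar|$. We obtain a real energy $E$ for which $|S\psi|\le C_K\zeta^{K+1}$.

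**Step 4: mass of the density of states.** For each real $x$ with $|x-x_c|\le\ell$, build $\phi$ from $\psi$ as in Step 1. Take $\phi=0$ in the blocks where both end values vanish; in the other blocks, $W\ne0$. Then $\phi$ is supported in $|n|\le\hbar^{-2}$, and
$$|\phi_0|\ge\tfrac12,\qquad\|(H(x)-E)\phi\|\le C_K\zeta^{K+1}/|\hbar| .$$

Let $r=4C_K\zeta^{K+1}/|\hbar|$, and let $\Pi(x)$ be the spectral projection of $H(x)$ onto $[E-r,E+r]$. The spectral theorem gives $\|\Pi(x)\phi\|^2\ge\frac12\|\phi\|^2$. Hence
$$\sum_{|n|\le\hbar^{-2}}\Pi(x)_{nn}\ge\tfrac12 .$$
Each diagonal entry has integral $\mathcal N([E-r,E+r])$ over $\mathbb T$. Integrating in $x$ gives
$$\mathcal N([E-r,E+r])\ge\ell\hbar^2/3\ge|\hbar|^3/3 .$$
Since $r=4C_K|\hbar|^{c_0(K+1)-1}$ and $K$ is arbitrary, the IDS is not Hölder of any order. This proves part 2.

**General $\kappa$.** Take $a=2\lambda\cos2\pi\kappa x$ with $\lambda>1$, and $b\equiv-1$. This is the almost Mathieu operator with frequency $\kappa\omega$ and phase $\kappa x$. On its spectrum, $L=\log\lambda$ and the acceleration is $\kappa$.

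Given $\beta_0\in(0,\infty)$, construct the continued fraction of $\omega$ by repeating three steps.

1. Choose a partial quotient at most $\kappa$ that makes the next denominator coprime to $\kappa$.
2. Choose a partial quotient at most $\kappa$ that makes the next denominator $q$ divisible by $\kappa$.
3. Choose the partial quotient $\lceil e^{\beta_0q}\rceil$.

Then $\beta(\omega)=\beta_0$. Since $\|(q/\kappa)\kappa\omega\|=\|q\omega\|$, we also have $\beta(\kappa\omega)\ge\kappa\beta_0$. By part 2, the IDS is not Hölder whenever $0<\log\lambda<2\kappa\beta(\omega)$. By compactness, the conclusion of Theorem 1 then fails at some energy in the spectrum. ∎
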